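# Genera of vertex operator algebras are finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Höhn's conjecture that only finitely many strongly rational vertex operator algebras have a given central charge and a given modular tensor category. No unitarity or positivity is assumed. In particular, there are finitely many holomorphic vertex operator algebras of each central charge, and every strongly rational vertex operator algebra is defined over a number field. We show that strongly rational vertex operator algebras are rigid in families, and that the members of a genus depend algebraically on finitely many parameters.

## 1. Introduction

A vertex operator algebra (VOA) is *strongly rational* if it is simple, self-contragredient, rational, $C_2$-cofinite and of CFT type. Its modules then form a modular tensor category $\operatorname{Rep}V$. By analogy with lattices, Höhn defined the *genus* of $V$ to be the pair $(\operatorname{Rep}V,c)$, where $c$ is the central charge. Working with unitary VOAs, he conjectured that every genus is finite [Hö, Conjecture 3.5]; see also [MR].

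Höhn and Scheithauer [HS] constructed the fake baby monster Lie algebra from one member of the genus $(\mathrm{Vect},24)$ of the moonshine module. Finiteness was open even for that genus.

**Previous results.** Finiteness was known in cases with an explicit classification. These include:

- holomorphic VOAs with $c\le16$ [DM];
- holomorphic VOAs with $c=24$ and $V_1\ne0$ [S, EMS, MS];
- many genera with at most four simple modules and $c\le24$ (see [MR]);
- VOAs whose central charge and effective central charge are both $1$ [C1].

Möller and Rayhaun [MR] reduced certain further genera to the holomorphic case. Miyamoto [Mi] bounded the weights of generators when $c=24$ and $V_1=0$. Deformation rigidity of strongly rational VOAs is also conjectured, and was proved for affine VOAs of positive integral level in [LQ].

**New results.**

**Theorem A.** *For every modular tensor category $\mathcal C$ and every $c$, there are only finitely many isomorphism classes of strongly rational VOAs $V$ of central charge $c$ with $\operatorname{Rep}V\simeq\mathcal C$.*

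**Corollary.**

1. *For each $N$ there are only finitely many strongly rational VOAs with $c\le N$ and at most $N$ simple modules.*
2. *Every strongly rational VOA is defined over a number field.*

For the rigidity theorem, let $O$ be the ring of functions holomorphic near a closed disc centred at $t=0$. It is a principal ideal domain. A *family* is a conformal vertex algebra $\mathcal V=\bigoplus_{n\ge0}\mathcal V_n$ over $O$ such that:

- each $\mathcal V_n$ is free of finite rank, $\mathcal V_0=O\mathbf 1$ and $L_1\mathcal V_1=0$;
- $\mathcal V$ is strongly generated by finitely many homogeneous vectors $a^i$ of positive weight.

**Theorem B.** *Let $\mathcal V$ be a family such that $V=\mathcal V/t\mathcal V$ is strongly rational. Then $\widetilde V=\mathcal V/t^2\mathcal V$ is isomorphic to the trivial deformation $V\otimes\mathbb C[t]/(t^2)$.*

Theorem A is not effective. It shows that there are finitely many holomorphic VOAs with $c=24$ and $V_1=0$, but not that there is only one. Theorem B concerns first-order deformations that come from families; we do not claim that all of $H^2(V,V)$ vanishes.

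**Method.** Sections 3–5 prove Theorem B. We choose bases in which the $t$-derivatives of all fields obey polynomial bounds, like the energy bounds of [CKLW]. Torus traces with one differentiated field then converge. They give a cocycle of the kind dual to first chiral homology [EH]. Semisimplicity turns this cocycle into a derivation $\partial/\partial t$.

Section 6 uses Wronskian estimates, in the tradition of [MMS], to parametrize a genus by finitely many numbers. Section 7 combines the two parts.

## 2. Conventions and quoted results

Write $Y(a,z)=\sum a_{(n)}z^{-n-1}$, and let $T$ be the translation operator. For a graded vertex algebra with grading operator $H$, Zhu's operators
$$Y[a,x]=Y(e^{xH}a,e^x-1)=\sum a[n]x^{-n-1}$$
define a vertex algebra structure with translation operator $T+H$. In the conformal case this structure has a grading operator $L[0]$ [Z]. We use contragredient modules, and skew-symmetric and adjoint intertwining operators, as in [FHL].

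Let $V$ be strongly rational, with simple modules $M_0=V,M_1,\dots$.

**(Q1)** $V$ is finitely strongly generated, and $\dim V_n\le e^{A\sqrt n}$ for some $A$ [GN]. Every weak module is a direct sum of copies of the $M_j$ [ABD]. The central charge and all weights are rational [DLM]. Self-contragredience gives $L_1V_1=0$ and nondegeneracy of the form $a_{(1)}b$ on $V_1$.

**(Q2)** Put $Z_j(u,\tau)=\operatorname{Tr}_{M_j}o(u)e^{2\pi i\tau(L_0-c/24)}$, where $o(u)$ is the zero mode. If $L[0]u=ku$, then
$$Z_i(u,-1/\tau)=\tau^k\sum_jS_{ij}Z_j(u,\tau)$$
[Z]. Up to sign, $S$ is the normalized $S$-matrix of $\operatorname{Rep}V$ [H3, DLN]. In particular $S_{00}\neq0$.

Two further results of Huang are stated in Section 6.

## 3. Polynomial bounds

In Sections 3–5, $\mathcal V$, $\widetilde V$ and $V$ are as in Theorem B.

A *letter* from $n$ to $n'$ is the mode of a generator $a^i$ that maps $\mathcal V_n$ to $\mathcal V_{n'}$. Its *degree* is $\operatorname{wt}a^i$ and its *height* is $\max(n,n')$. A *word* is a composable sequence of letters, and its degree is the sum of their degrees. We give $O$ the supremum norm.

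**Lemma 3.1.**

(a) *For $u\in\mathcal V_h$ there is a constant $C_u$ with the following property. The mode of $u$ from $\mathcal V_n$ to $\mathcal V_{n'}$ is an $O$-linear combination of words of degree at most $h$, whose letters have height at most $m=\max(n,n')$. The norms of the coefficients sum to at most $(2+m)^{C_u}$.*

(b) *There is $K$ such that every word $W$ from $0$ to $0$ satisfies*
$$|W\mathbf 1|\le\Lambda(W):=\prod_{\text{letters of }W}(2+\text{height})^{K\cdot\text{degree}}.$$

*Proof.* (a) Induct on $h$, and write $u_p=u_{(p+h-1)}$. The claim is clear for $\mathbf 1$, for the generators, and for $u=Tv$. It remains to treat $u=b_{(-1)}v$ with $b,v$ of positive weight. Here
$$u_p=\sum_{k\le-\operatorname{wt}b}b_kv_{p-k}+\sum_{k>-\operatorname{wt}b}v_{p-k}b_k .$$
Reverse the factors in the finitely many terms with $-\operatorname{wt}b<k<0$. This adds modes of the vectors $b_{(j)}v$ with $j\ge0$, which have weight less than $h$. Now every intermediate weight is at most $m$, and there are $O(m+1)$ nonzero terms. Apply the induction hypothesis.

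(b) Induct on the degree, and then on the sum of the heights. A nonempty word that stays in weight $0$ kills $\mathbf 1$. Otherwise let $n>0$ be the largest weight visited, and consider the last visit. It is entered by a letter $b$ from some $n_-\le n$ and left by a letter $a$ to some $n_+<n$. Both letters have height $n$. Write $ab=ba+[a,b]$.

The word containing $ba$ either vanishes, or its two new letters have heights $n_-$ and $n_+$. By induction its norm is at most $\frac{n+1}{n+2}\Lambda(W)$.

By the commutator formula and (a), $[a,b]$ is a combination of words of strictly smaller degree and of height at most $n$. The total coefficient is at most $(2+n)^C$, where $C$ depends only on $\mathcal V$. These words contribute at most $(2+n)^{C-K}\Lambda(W)$. Take $K=C+1$. ∎

**Proposition 3.2.** *There are Hermitian norms on the $V_n$ and a graded $\mathbb C[t]/(t^2)$-linear identification $\widetilde V=V\oplus tV$ with the following property. For $a\in\widetilde V$ write $Y(a,z)=Y_0(a,z)+tY_1(a,z)$, with $Y_0,Y_1$ acting on $V$. Then the modes of $Y_0(a,z)$ and $Y_1(a,z)$ from $V_n$ to $V_{n'}$ have norm at most $(2+n+n')^{C_a}$.*

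*Proof.* Choose $K'$ so large that
$$\sum_i\sum_{n\ge0}(2+n)^{2K\operatorname{wt}a^i-2K'}\le\tfrac12,$$
and put $\mu(W)=\prod(2+\text{height})^{K'}$. The sum of $(\Lambda(W)/\mu(W))^2$ over all words starting at a given weight is then at most $2$. On the fibre of $\mathcal V_n$ at $t$ define
$$\|v\|_t^2=\sum_{W:\,n\to0}\mu(W)^{-2}|Wv|^2 .$$
The module $\mathcal V_n$ is spanned by words applied to $\mathbf 1$. So by Lemma 3.1(b) this series defines a semidefinite Hermitian form, continuous in $t$. By construction, a letter of height $m$ has norm at most $(2+m)^{K'}$.

Since $V$ is simple, the words $n\to0$ separate the points of $V_n$. Hence for each $n$ the form is definite for all but finitely many $t$. Choose a circle $|t|=\rho$ on which it is definite for every $n$.

On this circle, approximate the $n$-th form within a factor $2$ by a positive definite matrix trigonometric polynomial. By the matrix Fejér–Riesz theorem [R], the latter equals $Q_n(t)^*Q_n(t)$ for a matrix polynomial $Q_n$ that is invertible on $|t|\le\rho$.

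Use $Q_n$ to change the basis of $\mathcal V_n$ over this disc. A letter of height $m$ becomes a holomorphic matrix of norm at most $2(2+m)^{K'}$ on the circle. Lemma 3.1(a) gives polynomial bounds on the circle for the modes of every vector. Cauchy's formula then bounds their values and derivatives at $0$. ∎

## 4. A cocycle from traces

Put $z=e^x-1$. For $k\ge1$ let
$$\mathcal R_k=\big((1+z)/z^2\big)^k\,\mathbb C[z^{-1}].$$
These are the rational functions of $e^x$ that have poles only at $e^x=1$ and are $O(e^{-k|\operatorname{Re}x|})$ as $\operatorname{Re}x\to\pm\infty$. The space $\mathcal R_k$ is stable under $f\mapsto f'=df/dx$. Write
$$a(f)=\operatorname{Res}_xf(x)Y[a,x].$$
The symbol $\int$ denotes $\frac1{2\pi i}$ times the integral from right to left along a horizontal line. Unless stated otherwise, the line is $\operatorname{Im}x=\pi$.

For $f,g\in\mathcal R_k$ and $m\in\{0,1\}$, consider the kernel
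$$\kappa(x,y)=f(x)g(y)(e^{x-y}-1)^{-m}.$$
Write its expansions at $y=0$, at $x=0$ and at $x=y$ as
$$\sum_j f_j(x)y^j,\qquad\sum_j g_j(y)x^j,\qquad\sum_j e_j(y)(x-y)^j.$$
All the functions $f_j,g_j,e_j$ lie in $\mathcal R_k$. In any graded vertex algebra, the Jacobi identity gives
$$\sum_ja(f_j)\,b[j]u-\sum_jb(g_j)\,a[j]u=\sum_j(a[j]b)(e_j)\,u.\tag{1}$$

Let $\ell_j(u)$ be the trace of $o(u)$ on the $L_0=0$ eigenspace of $M_j$, and put $\ell=\sum_jS_{0j}\ell_j\in V^*$. We also regard $\ell$ as a functional on $\widetilde V$.

**Proposition 4.1.** *For some $k$ there is a trilinear form $\varphi(a,f;u)$ on $\widetilde V\times\mathcal R_k\times\widetilde V$ with the following properties.*

(i) $\varphi(a,f;tu)=0$, $\ \varphi(\mathbf 1,f;u)=0$, *and* $\varphi((T+H)a,f;u)=-\varphi(a,f';u)$.

(ii) $\varphi(t\mathbf 1,f;u)=\ell(u)\int f$.

(iii) *For every kernel $\kappa$ as above,*
$$\sum_j\varphi(a,f_j;b[j]u)-\sum_j\varphi(b,g_j;a[j]u)=\sum_j\varphi(a[j]b,e_j;u).$$

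*Proof.* For $0<\varepsilon\le1$ put $q=e^{-2\pi/\varepsilon}$ and $w=e^{-i\varepsilon x}$. Define
$$X(a,x)=Y\big(w^{L_0}(-i\varepsilon)^{L[0]}a,\,w\big)=X_0(a,x)+tX_1(a,x),$$
$$\langle B\rangle=q^{c/24}\operatorname{Tr}_V\big(B\,e^{-2\pi\varepsilon(L_0-c/24)}\big).$$
The matrix elements of $X(a,x)X(b,y)$ and $X(b,y)X(a,x)$ converge to the same rational function of the exponentials. Its expansion at $x=y$ is $X(Y[a,x-y]b,y)$. Also $X_i(a,x)=w^{L_0}X_i(a,0)w^{-L_0}$.

By Proposition 3.2 and (Q1), the trace $\langle X_{i_1}(a_1,x_1)\cdots X_{i_p}(a_p,x_p)\rangle$ converges absolutely for
$$\operatorname{Im}x_1>\dots>\operatorname{Im}x_p>\operatorname{Im}x_1-2\pi.$$
By cyclicity, the last field may be moved to the front if $2\pi i$ is added to its argument.

On $\operatorname{Im}x=\pi$, the function $\langle X_1(a,x)X_0(u,0)\rangle$ is bounded by a constant times
$$q^{c/24}\sum_{n,n'}e^{A\sqrt n}(2+n+n')^Ce^{-\pi\varepsilon(n+n')}=O(q^{-k_0}).\tag{2}$$
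The integer $k_0\ge 0$ can be chosen independently of $a$ and $u$. Indeed $A\sqrt n-\pi\varepsilon n/2\le A^2/(2\pi\varepsilon)$, and the exponent $C$ contributes only a power of $1/\varepsilon$. Put $k=k_0+1$.

Choose a linear functional $\mathrm{LIM}$ on the space of all functions of $\varepsilon$ that extends $\lim_{\varepsilon\to0}$ and kills $q^\lambda$ for all $\lambda<0$. This is possible because these powers are linearly independent modulo convergent functions. Define
$$\varphi(a,f;u)=\mathrm{LIM}\int f(x)\,\langle X_1(a,x)X_0(u,0)\rangle\,dx.$$

Property (i) is immediate, using integration by parts. By (Q2) at $\tau=i/\varepsilon$,
$$\langle X_0(u,0)\rangle=\sum_jS_{0j}\operatorname{Tr}_{M_j}o(u)q^{L_0}.$$
Since $X_1(t\mathbf 1,x)=\mathrm{id}$, this proves (ii).

For (iii), put
$$A_{ij}=\langle X_i(a,x)X_j(b,y)X_0(u,0)\rangle\qquad(2\pi>\operatorname{Im}x>\operatorname{Im}y>0),$$
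$$B_{ij}=\langle X_j(b,y)X_i(a,x)X_0(u,0)\rangle\qquad(2\pi>\operatorname{Im}y>\operatorname{Im}x>0).$$
The integrals $\iint\kappa A_{ij}$ and $\iint\kappa B_{ij}$ do not depend on the choice of horizontal lines within these regions.

Fix $x$ with $\operatorname{Im}x=\pi$. We claim that $A_{10}(x,y)$ and $B_{10}(x,y+2\pi i)$ glue to a meromorphic function of $y$ on $|\operatorname{Im}y|<\pi$. It has period $2\pi/\varepsilon$, poles only in $(2\pi/\varepsilon)\mathbb Z$, and expansion $\langle X_1(a,x)X_0(Y[b,y]u,0)\rangle$ at $0$.

To see this, fix the weights on the two sides of the adjacent pair $X_0(b,y),X_0(u,0)$. Each resulting term has the stated properties. After multiplication by a fixed power of $e^{-i\varepsilon y}-1$, all terms are Laurent polynomials in $e^{-i\varepsilon y}$. Their sum converges uniformly on $\operatorname{Im}y=\pm\pi/2$, hence between these lines by the maximum principle. This proves the claim.

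Now apply the residue theorem in $y$. At a pole $y=\lambda\ne0$, each derivative of $\kappa$ is $O(e^{-k|\operatorname{Re}x|-k|\lambda|})$, and the principal part of the trace obeys (2). So these poles contribute $O(q^{k-k_0})$ in total, and
$$\iint\kappa(A_{10}-B_{10})=\sum_j\int f_j\,\langle X_1(a,x)X_0(b[j]u,0)\rangle+o(1).$$
Symmetrically,
$$\iint\kappa(B_{01}-A_{01})=\sum_j\int g_j\,\langle X_1(b,y)X_0(a[j]u,0)\rangle+o(1).$$

Finally, $X_1X_0+X_0X_1$ is the coefficient of $t$ in the product $XX$ on $\widetilde V$. The same argument therefore glues $A_{10}+A_{01}$ to $B_{10}+B_{01}$ across $\operatorname{Im}x=\operatorname{Im}y=\pi$. The poles $x=y+\lambda$ with $\lambda\neq0$ contribute $O(\varepsilon^{-1}q^{k-k_0})$. Hence
$$\iint\kappa(A_{10}+A_{01}-B_{10}-B_{01})=\sum_j\int e_j\,\langle X_1(a[j]b,y)X_0(u,0)\rangle+o(1).$$
The first left-hand side minus the second equals the third. Applying $\mathrm{LIM}$ gives (iii). ∎

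## 5. Proof of Theorem B

We shall build a square-zero extension of $\widetilde V$ in which a lift of $t\mathbf 1$ has nonzero translation derivative. The difference between $T$ and $L_{-1}$ on that extension will give $\partial/\partial t$.

### 5.1. Trivializing the cocycle on a cover

Let $B$ be the ideal of polynomials without constant term in the differential algebra $\mathbb C[s,\partial s,\partial^2s,\dots]$, where $\partial^is$ has weight $i$. Then $L=\widetilde V\otimes B$ is a graded Lie conformal algebra. The operator $T$ is injective on $L$, as one sees from the component of highest weight in $B$. Hence $L$ is torsion-free, and so flat, over $\mathbb C[T+H]$.

Let $F$ be the universal enveloping vertex algebra of $L$ [K]. Setting $s=1$ gives a graded surjection $p:F\to\widetilde V$. We pull $\varphi$ back along $p$.

**Lemma 5.1.** *There is $\Psi\in F^*$ such that every $a\in F$ admits an integer $k(a)\ge k$ with*
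$$\Psi(a(f)u)=\varphi(a,f;u)\qquad\text{for all }f\in\mathcal R_{k(a)},\ u\in F.\tag{3}$$

*Proof.* In the coordinate $x$, the Lie algebra of modes of $L$ is $\mathfrak g=L\otimes_{\mathbb C[T+H]}\mathbb C((x))$, where $T+H$ acts on series by $-d/dx$. We have $F=U(\mathfrak g)/U(\mathfrak g)\mathfrak g_+$, where $\mathfrak g_+$ is defined using $\mathbb C[[x]]$.

We have $\mathcal R_k\cap\mathbb C[[x]]=0$. So, by flatness, $\mathfrak h=L\otimes_{\mathbb C[T+H]}\mathcal R_k$ is a subalgebra of $\mathfrak g$ that meets $\mathfrak g_+$ trivially. By the Poincaré–Birkhoff–Witt theorem, $F$ is free over $U(\mathfrak h)$. Thus the Chevalley–Eilenberg sequence
$$\textstyle\bigwedge^2\mathfrak h\otimes F\to\mathfrak h\otimes F\to F$$
is exact. By (i), $\varphi$ is a functional on the middle term. By (iii) with $m=0$, it kills the image of the first map. So there is $\Psi$ satisfying (3) for all $a\in L$.

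Let $F_{(l)}$ be the span of the vectors $a_1[-1]\cdots a_i[-1]\mathbf 1$ with $i\le l$ and $a_1,\dots,a_i\in L$. These spaces exhaust $F$, and are stable under $a[j]$ for $a\in L$ and $j\ge0$.

We prove (3) on $F_{(l)}$ by induction. For the vector $\mathbf 1$ both sides vanish, since $\operatorname{Res}_0f=0$. Let $a\in L$ and $b\in F_{(l)}$. Take $m=1$ and $f,g\in\mathcal R_{k'}$ with $k'$ large, and compare $\Psi$ of (1) with (iii). All terms agree by induction, except possibly the terms with $j=-1$ on the right. Hence those agree too. Since $e_{-1}=fg$, and such products span $\mathcal R_{2k'}$, this proves (3) for $a[-1]b$. ∎

### 5.2. Modules of functionals

The following construction is Li's regular representation [Li]. We include a proof because our algebras have no conformal vector.

Let $M$ be a module over a graded vertex algebra $A$. Let $D(M)$ consist of those $\lambda\in M^*$ such that, for each $a\in A$:

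- every $\lambda(Y(a,z)m)$ is the expansion at $0$ of a rational function with poles only at $0,-1,\infty$;
- the orders of the poles at $-1$ and $\infty$ are bounded independently of $m$.

For homogeneous $a$ we have $a(f)=\operatorname{Res}_zf\cdot(1+z)^{\operatorname{wt}a-1}Y(a,z)$. Therefore $\lambda\in D(M)$ provided that for each $a$ there is $k'$ with $\lambda(a(\mathcal R_{k'})M)=0$.

**Lemma 5.2.** *$D(M)$ is an $A$-module, where $(Y(a,y)\lambda)(m)$ is the expansion of $\lambda(Y(a,z)m)$ at $z=-1+y$.*

*Proof.* For large $N$, independent of $m$, consider
$$(z-z')^N(1+z)^N(1+z')^N\,\lambda(Y(a,z)Y(b,z')m).$$
By locality, either field may be placed on the left. So this is a Laurent polynomial whose degree in each variable is bounded above independently of $m$. We obtain a rational function $G(z,z')$, and the coefficients of $Y(b,y')\lambda$ lie in $D(M)$. The three terms of the Jacobi identity, applied to $\lambda$ and evaluated at $m$, are the three standard expansions of $G(-1+y,-1+y')$. ∎

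Put $I=\ker p$ and $J=\ker(F\to V)$. We apply the lemma to
$$A=F+\delta I\ \subset\ M=F+\delta J\ \subset\ F[\delta]/(\delta^2).$$
Then $D(M)=D_0\oplus D_1$ with $D_0\subset F^*$ and $D_1\subset J^*$. Both summands are $F$-modules, and $\delta I$ maps $D_1$ to $D_0$. Restriction to $J$ is an $F$-module map $d:D_0\to D_1$. The definitions give
$$d\circ(\delta b)_{(n)}=b_{(n)},\qquad(\delta b)_{(n)}\circ d=b_{(n)}\qquad(b\in I).\tag{4}$$
Thus $Q=\operatorname{coker}d$ is a weak $\widetilde V$-module. Also $N=\ker d=D(V)$ is a weak $V$-module, and is semisimple by (Q1).

Let $\theta=t\mathbf 1\otimes s\in F$ and $\eta=T\theta$. Then $p(\theta)=t\mathbf 1$ and $\eta\in I$. Define
$$\nu=(\delta\eta)_{(0)}:D_1\to D_0.$$
Since $\eta_{(0)}=0$, the map $\nu$ commutes with $F$, and (4) gives $d\nu=0$ and $\nu d=0$. So $\nu$ induces a module map $Q\to N$.

### 5.3. A vacuum vector

**Lemma 5.3.** *There are $\Omega\in D_1$ and a $V$-module map $\operatorname{pr}:N\to V$ such that $\operatorname{pr}(\nu\Omega)=\mathbf 1$, and $a_{(j)}\Omega\in dD_0$ for all $a\in F$ and $j\ge0$.*

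*Proof.* The right side of (3) vanishes if $u\in J$ or $a\in I$. Hence $\Psi|_J\in D_1$.

Choose $g\in\mathbb C[z^{-1}]$ such that $g-1$ vanishes to high order at $-1$ and $g$ vanishes to high order at $\infty$. Then $g'\in\mathcal R_{k(\theta)}$. The residue theorem and (ii) give
$$\nu(\Psi|_J)(u)=\operatorname{Res}_{z=-1}\Psi(Y(\eta,z)u)=-\Psi(\eta(g)u)=\Psi(\theta(g')u)=\frac{\ell(u)}{2\pi i}.$$
So $\ell\in\nu(Q)$.

For $m'\in M_j'$, associativity shows that
$$m\mapsto\big(u\mapsto\langle m',Y(u,1)m\rangle\big)$$
is a module map $M_j\to N$. Thus $\ell_j$ lies in the $M_j$-isotypic part of $N$, and $\ell_0$ is the image of $\mathbf 1$ under an embedding $V\to N$. Since $S_{00}\ne0$, the submodule $\nu(Q)$ contains this copy of $V$. Let $\operatorname{pr}$ be a projection onto it. By semisimplicity, the embedding lifts to a map $\gamma:V\to Q/tQ$.

We now lift $\gamma$ to a map $\widetilde V\to Q$. Let $E_0\subset Q\oplus\widetilde V$ consist of the pairs $(m,v)$ with $\bar m=\gamma(\bar v)$, where bars denote reduction modulo $t$. The projection $tE_0\to t\widetilde V$ is bijective: if $tv=0$, then $\bar v=0$, so $\bar m=0$ and $tm=0$.

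The surjection of $V$-modules $E_0/tE_0\to V$ has a section. The preimage in $E_0$ of the image of this section maps isomorphically onto $\widetilde V$. This gives the lift. Let $\Omega$ represent the image of $\mathbf 1$ in $Q$. ∎

### 5.4. The derivation

For an $A$-module $P$ put $\widehat P=P((y))/P[[y]]$. Let $a\in A$ act by $Y(a,z+y)$, and let $T=\partial_y$. Then $A\oplus\widehat P$ is a vertex algebra in which $\widehat P$ is a square-zero ideal. Products with $\widehat P$ on the left are defined by skew-symmetry. Explicitly, for $\xi=\sum_{j\ge0}\xi_jy^{-j-1}$,
$$(a_{(n)}\xi)_j=\sum_{i\ge0}(-1)^i\binom ni a_{(n-i)}\xi_{j+i},\qquad(\xi_{(n)}b)_j=-\sum_{i\ge0}(-1)^{n+i}\binom ni b_{(n+j-i)}\xi_i .$$
These are the two sums in the iterate formula for $(a_{(n)}b)_{(j)}$. Hence
$$\mathcal D(a)=Y(a,y)\Omega\bmod D(M)[[y]]$$
is a derivation from $A$ to $\widehat{D(M)}$.

Consider the subalgebra
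$$F^+=\{(a,\xi)\in F\oplus\widehat{D_0}:\ d\xi=\mathcal D(a)\}.$$
It maps onto $F$ by Lemma 5.3. By (4), it contains $I^+=\{(b,\mathcal D(\delta b)):b\in I\}$. This subspace is $T$-stable. It is an ideal because, again by (4),
$$a_{(n)}\mathcal D(\delta b)+\xi_{(n)}b=a_{(n)}\mathcal D(\delta b)+\mathcal D(a)_{(n)}\delta b=\mathcal D(\delta\,a_{(n)}b)$$
for $(a,\xi)\in F^+$. The quotient $F^+/I^+$ is a square-zero extension of $\widetilde V$ by $\widehat N$.

The map
$$\sigma:\widehat N\to V,\qquad \sigma(\xi)=\operatorname{pr}\operatorname{Res}_ye^{-yL_{-1}}\xi(y),$$
is a surjective module map that commutes with $T$. Dividing by its kernel, we obtain a square-zero extension
$$0\to V\xrightarrow{\ \iota\ }E\to\widetilde V\to0 .$$

Let $\hat\theta\in E$ be the class of some $(\theta,\xi)\in F^+$. Then
$$T\hat\theta=\iota\sigma\big(\partial_y\xi-\mathcal D(\delta\eta)\big).$$
The residue of $\partial_y\xi-\mathcal D(\delta\eta)$ is $-\nu\Omega$, so $T\hat\theta=\iota(-\mathbf 1+L_{-1}v)$ for some $v\in V$. Replacing $\hat\theta$ by $\hat\theta-\iota v$, we get
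$$T\hat\theta=-\iota\mathbf 1.$$
This vector is central. Since $(T\hat\theta)_{(j+1)}=-(j+1)\hat\theta_{(j)}$, the vector $\hat\theta$ is central too.

Let $\hat\omega\in E$ lift the conformal vector. The derivation $\hat\omega_{(0)}-T$ of $E$ takes values in $\iota V$, kills $\iota V$, and sends $\hat\theta$ to $\iota\mathbf 1$. It therefore induces a derivation
$$\Delta:\widetilde V\to V,\qquad\Delta(t\mathbf 1)=\mathbf 1.$$
Replace $\Delta$ by its weight-preserving component. Since $\Delta(tv)=\bar v$, the kernel of $\Delta$ is a graded subalgebra that maps isomorphically onto $V$. So $\widetilde V\cong V\otimes\mathbb C[t]/(t^2)$ as graded vertex algebras.

Under this isomorphism the conformal vector becomes $\omega+t\zeta$, with $\zeta\in V_2$, $\zeta_{(1)}=0$ and $\zeta_{(2)}V_1=0$. Skew-symmetry gives $0=\zeta_{(1)}\omega=2\zeta-TL_1\zeta$, so $\zeta=Tb$ for some $b\in V_1$. Then $b_{(1)}V_1=0$, so $b=0$ by (Q1). This proves Theorem B. ∎

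## 6. A genus depends on finitely many parameters

Fix $(\mathcal C,c)$, and let $\Sigma$ be a set of representatives of the genus. For each $V\in\Sigma$ fix an equivalence $\mathcal C\simeq\operatorname{Rep}V$, taking the simple objects $X_j$ to the modules $M_j$. The twist of $\mathcal C$ determines the weights of $M_j$ modulo $\mathbb Z$.

Fixed bases of the spaces $\operatorname{Hom}(X_i\otimes X_j,X_k)$ give *basic* intertwining operators $\mathcal Y$ for each $V$. We arrange that these include the module actions. Let $\pi_h$ denote projection to weight $h$. Let $r$ be an upper bound for all the numbers
$$\dim\operatorname{Hom}(X_i\otimes X_j\otimes X_k,X_l)\qquad\text{and}\qquad\sum_k\dim\operatorname{Hom}(X_i\otimes X_j\otimes X_k,X_k).$$

**(Q3)** [H1, H3] Let $m_1,m_2,m_3$ be homogeneous vectors of simple modules, and let $m_4$ be a homogeneous dual vector. Denote their weights by $h_i$. Form three vectors of functions, indexed by pairs of basic operators:
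$$P^0=\langle m_4,\mathcal Y(m_1,1)\mathcal Y'(m_2,z)m_3\rangle,$$
$$P^1=\langle m_4,\mathcal Y(\mathcal Y'(m_1,1-z)m_2,z)m_3\rangle,$$
$$P^\infty=\langle m_4,\mathcal Y(m_2,z)\mathcal Y'(m_1,1)m_3\rangle.$$
They converge near $0$, $1$ and $\infty$ respectively, and continue to multivalued holomorphic functions on $\mathbb C\setminus\{0,1\}$. They are related by the invertible fusing and braiding matrices of $\mathcal C$, which do not depend on $V$.

**(Q4)** [H2] Let $u\in M_j$ and $u'\in M_j'$ have weight $h$. Let $\mathcal U=(2\pi i)^{L_0}\exp(\sum_{n\ge1}\alpha_nL_n)$ be the change-of-coordinate operator for $e^{2\pi ix}-1$. Put $w=e^{2\pi ix}$ and $q=e^{2\pi i\tau}$. The traces
$$\Phi(x,\tau)=\operatorname{Tr}_{M_k}\mathcal Y(\mathcal Uu',1)\,\mathcal Y'(w^{L_0}\mathcal Uu,w)\,q^{L_0-c/24}$$
converge absolutely for $0<\operatorname{Im}x<\operatorname{Im}\tau$. They continue to multivalued holomorphic functions on $x\notin\mathbb Z+\mathbb Z\tau$. Their span has dimension at most $r$. It is stable under monodromy, under lattice translations, and under the action of $SL_2(\mathbb Z)$ in weight $2h$.

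### 6.1. Two Wronskian estimates

Each expansion in (Q3) is a sum over the weight of the intermediate vector.

**Lemma 6.1.** *Take a linear combination of four-point functions with the same module labels and weights $h_i$, possibly belonging to different $V\in\Sigma$. Suppose that its three expansions contain no intermediate weight below $n_0$, $n_1$ and $n_\infty$ respectively. If*
$$n_0+n_1+n_\infty>h_1+h_2+h_3+h_4+r,$$
*then the combination vanishes.*

*Proof.* Otherwise its components span a monodromy-invariant space of dimension $d$ with $1\le d\le r$. Monodromy multiplies the Wronskian by constants, so the orders of the Wronskian on $\mathbb P^1$ sum to zero. Its orders at $0,1,\infty$ are at least
$$d(n_0-h_2-h_3)-\tbinom d2,\qquad d(n_1-h_1-h_2)-\tbinom d2,\qquad d(n_\infty+h_2-h_4)+\tbinom d2,$$
and its other orders are nonnegative. The sum is positive, a contradiction. ∎

**Lemma 6.2.** *Let $E$ be a space of holomorphic functions on the upper half-plane, of finite dimension $d\ge1$, stable under $SL_2(\mathbb Z)$ in real weight $k$. If all its elements are $O(|q|^e)$, then $e\le(k+d-1)/12$.*

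*Proof.* Divide the Wronskian by the power of the Dedekind eta function of weight $d(k+d-1)$. The quotient transforms by a character of $SL_2(\mathbb Z)$. Its twelfth power is a nonzero holomorphic invariant function, so it cannot tend to zero at $i\infty$. ∎

### 6.2. Characters

**Lemma 6.3.** *For every $V\in\Sigma$, all weights of all $M_j$ are at least $-r$. Only finitely many vectors of characters occur in $\Sigma$.*

*Proof.* For the basic operator $M_j'\times M_j\to V$, the formula for adjoint intertwining operators gives
$$\pi_0\mathcal Y(m,1)x=\text{const}\cdot\langle e^{L_{-1}}e^{L_1}e^{\pi iL_0}m,\,x\rangle\,\mathbf 1,\qquad\text{const}\ne0.\tag{5}$$
As $m$ ranges over the vectors of weight at most $h$, these functionals separate the points of $(M_j)_h$.

Insert a nonzero tensor from $(M_j)_h\otimes(M_j)_h$ in place of $m_2\otimes m_3$. By (5), the vacuum term of $P^1$ is nonzero for some $m_1$ of weight at most $h$ and some $m_4$ of weight $h$. We use this nonvanishing twice.

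First let $h$ be the least weight occurring in any module. Lemma 6.1 gives $3h\le4h+r$, so $h\ge-r$.

Next let $h$ be arbitrary, and apply Lemma 6.1 with $n_1=n_\infty=-r$. It shows that the maps $x\otimes y\mapsto\pi_n\mathcal Y(x,1)y$ with $n\le4h+3r$ are jointly injective on $(M_j)_h^{\otimes2}$. Writing $D(n)=\sum_k\dim(M_k)_{\le n}$, we get
$$\big(\dim(M_j)_h\big)^2\le r\,D(4h+3r).\tag{6}$$

Split $\Sigma$ according to the sign in (Q2). In each part, all character vectors transform under the same representation of $SL_2(\mathbb Z)$. Put $m=|c|/24+r$. By Lemma 6.2, a linear combination of these vectors vanishes if its coefficients in weights at most $m$ vanish. So every $\dim(M_j)_n$ is a fixed linear function of the dimensions in weights at most $m$. In particular $D(n)\le C_nD(m)$.

Together with (6), this gives $D(m)^2\le C\,D(m)$, with $C$ independent of $V$. Thus $D(m)$ is bounded, and only finitely many character vectors occur. ∎

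### 6.3. Generation

**Lemma 6.4.** *There is $N\ge2$, depending only on the genus, such that for all $h>N$:*

(a) *the dual of $(M_j)_h$ is spanned by the functionals $\langle y',L_k\,\cdot\,\rangle$ with $k\ge1$ and the functionals $\langle y',\mathcal Y(v,1)\,\cdot\,\rangle$ with $\operatorname{wt}v+\operatorname{wt}y'\le h-r-1$;*

(b) *$(M_j)_h$ is spanned by the vectors $L_{-k}y$ with $k\ge1$ and the vectors $\pi_h\mathcal Y(v,1)y$ with $\operatorname{wt}v+\operatorname{wt}y\le h-r-1$.*

*Here $v,y,y'$ range over homogeneous vectors of all simple modules.*

*Proof.* Part (b) follows from (a) for $M_j'$ by taking adjoints.

Suppose that $0\ne u\in(M_j)_h$ is killed by all the functionals in (a). Then $u$ is primary. By skew-symmetry, $\langle y',\mathcal Y(u,z)v\rangle=0$ whenever $\operatorname{wt}v+\operatorname{wt}y'\le h-r-1$. Choose $u'\in(M_j')_h$ with $\langle u',u\rangle=1$. Each trace in (Q4) then has the form
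$$\Phi=\sum_{m+n>h-r-1}c_{mn}\,w^{m-n}q^{n-c/24}.$$

Let $E_1,E_2,E_3$ be the spaces of functions of $\tau$ obtained by evaluating the span of these traces at $x=\frac12$, $\frac\tau2$ and $\frac{1+\tau}2$. By (Q4), $SL_2(\mathbb Z)$ permutes the three spaces transitively, acting in weight $2h$. The displayed expansion shows that the elements of $E_2$ and $E_3$ are
$$O\big(|q|^{(h-r-1)/2-c/24}\big).$$

Now consider $x$ near $\frac12$. Let $\lambda_k\ge-r$ be the least weight of $M_k$. The function $q^{c/24-\lambda_k}\Phi$ is periodic in $\tau$, and its Fourier coefficients are holomorphic in $x$. The negative ones vanish for $\operatorname{Im}x>0$, hence identically. So the elements of $E_1$ are $O(|q|^{-r-c/24})$.

For the trace over $V$, equation (5) and $L_1u=0$ show that the coefficient of $q^{-c/24}$ is a nonzero multiple of $w^h(1-w)^{-2h}$. Hence $E_1\ne0$. By transitivity, $E_2$ and $E_3$ are nonzero too.

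The products $f_1f_2f_3$ with $f_i\in E_i$ therefore span a nonzero space of dimension at most $r^3$, stable in weight $6h$. Lemma 6.2 gives
$$h-2r-1-\frac c8\ \le\ \frac h2+\frac{r^3}{12},$$
which bounds $h$. ∎

### 6.4. Algebraic dependence

By Lemma 6.3 we may split $\Sigma$ into finitely many parts, and so assume that all $V\in\Sigma$ have the same characters.

For each $V$ choose bases of all $(M_j)_h$ with $h\le N$, using $\mathbf 1$ for $V_0$. Record the coordinates of $\omega$ and all three-point constants $\langle m',\mathcal Y(x,1)y\rangle$ in these weights. This defines a map from $\Sigma$ to a finite-dimensional affine space.

Give $\Sigma$ the induced Zariski topology. A function on an open subset of $\Sigma$ is *regular* if it is locally a quotient of polynomials with nonvanishing denominator. A *vector bundle* on $\Sigma$ is a collection of vector spaces with local frames whose transition matrices are regular.

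**Proposition 6.5.** *All the spaces $(M_j)_h$ form vector bundles on $\Sigma$, in such a way that three-point functions of regular sections are regular.*

*Proof.* This holds in weights at most $N$ by construction. The possible weights form a discrete set that is bounded below. So let $n>N$, and assume the statement in weights less than $n$.

Call a local section of $(M_j)_n$, or of its dual, *special* if it is formed as in Lemma 6.4 from regular sections. Its constituents have weight less than $n$, because all weights are at least $-r$.

We claim that $\langle m',\mathcal Y(x,1)y\rangle$ is regular whenever each entry is either special, or regular of weight less than $n$. We induct on the number of special entries. Choose one special entry.

*Case 1: the entry is a Virasoro descendant.* Apply the commutator and iterate formulas for $\omega$, and the $L_{-1}$-derivative property. They express the three-point function as a constant linear combination of others. In each of these, the chosen entry is replaced by its constituent, and another entry $v$ may be replaced by $L_iv$ with $i\ge1$.

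Such an $L_iv$ is a regular section of weight less than $n$. Indeed, its coordinates are three-point functions involving $\omega$ that have fewer special entries than the original one. So the induction hypothesis applies.

*Case 2: the entry is built from two constituents by a basic operator.* Then the three-point function is a coefficient, at intermediate weight $n$, of an expansion in (Q3). The four external vectors are the two constituents and the two remaining entries. Their weights sum to at most $3n-r-1$.

Consider the linear span, over all $V\in\Sigma$, of the four-point functions with these labels and weights. By Lemma 6.1, an element of this span is determined by its coefficients at intermediate weights less than $n$ in the three expansions. Our coefficient is therefore a linear combination of those finitely many coefficients, with constants independent of $V$.

Each of those coefficients is a sum, over a local frame of an intermediate space, of products of two three-point functions with fewer special entries. It is thus regular. This proves the claim.

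Taking $x=\mathbf 1$, we see that special sections pair regularly with special dual sections. Both kinds span every fibre, and the fibre dimension is constant. Locally, choose bases of special sections and special dual sections with invertible pairing matrix. All other special sections then have regular coordinates in these bases. This defines the bundle structure in weight $n$, and the claim completes the induction. ∎

## 7. Proof of Theorem A and the Corollary

Keep $\Sigma$ as in §6.4. Write its members as $V^s$ for $s\in\Sigma$, and put $d_n=\dim V^s_n$. We also write $s$ for the corresponding point of affine space.

By Noetherian induction, it suffices to prove the following for each subset of $\Sigma$, which we again call $\Sigma$:

> If the closure $Z$ of $\Sigma$ is irreducible, then all $V^s$ with $s$ in some nonempty open subset of $\Sigma$ are isomorphic.

Choose $s_0\in\Sigma$ that is a smooth point of $Z$. Choose $w\ge2$ such that $V^{s_0}$ is strongly generated in weights at most $w$.

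The *truncation* of a VOA consists of $V_{\le2w}$, the vectors $\mathbf 1$ and $\omega$, and all products within $V_{\le2w}$. Truncations with chosen bases are points of an affine space $\mathbb A$. The group $\Gamma=\prod_{n=1}^{2w}GL(d_n)$ acts on $\mathbb A$ by change of basis.

By Proposition 6.5, a frame near $s_0$ gives a morphism $\mu:Z^\circ\to\mathbb A$ on a smooth open neighbourhood of $s_0$ in $Z$. It sends each $s\in\Sigma\cap Z^\circ$ to the truncation of $V^s$. Shrink $Z^\circ$ so that, for these $s$, the space $V^s_{\le2w}$ is spanned by normally ordered monomials in vectors of weight at most $w$.

**Step 1: at each $s\in\Sigma\cap Z^\circ$, the image of $d\mu$ is tangent to the orbit $\Gamma\mu(s)$.**

Choose $w'\ge2w$ such that $V^s$ is strongly generated in weights at most $w'$. Near $s$, extend the frame to weights at most $2w'$. Call the frame vectors of weights $1,\dots,w'$ generators. Choose an affine neighbourhood $\operatorname{Spec}R\subset Z^\circ$ of $s$ such that:

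- the structure constants of the extended frame lie in $R$;
- every frame vector is an $R$-linear combination of normally ordered monomials in the generators.

Let $\mathcal W$ be the $R$-span of all these monomials inside $\prod V^{s'}$, where $s'$ runs over $\Sigma\cap\operatorname{Spec}R$. The products $a_{(j)}b$ of generators with $j\ge0$ lie in $\mathcal W$. Hence $\mathcal W$ is a vertex algebra over $R$.

Each $\mathcal W_n$ is a finitely generated module of regular sections, and these sections span the fibre $V^s_n$. Since $\Sigma$ is dense, $\mathcal W_n$ is free of rank $d_n$ after localization at $s$, with fibre $V^s_n$.

Let $\gamma$ be a small holomorphic disc in $\operatorname{Spec}R$ through $s$, with any prescribed tangent vector. Then $(\mathcal W\otimes_RO)/\text{torsion}$ is a family with central fibre $V^s$ and truncation $\mu(\gamma(t))$. By Theorem B, the derivative of $\mu\circ\gamma$ at $0$ comes from an infinitesimal change of basis. This proves Step 1.

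**Step 2: the truncations are generically isomorphic.**

Let $Z'$ be the closure of the image of
$$\Gamma\times Z^\circ\to\mathbb A,\qquad(g,s)\mapsto g\mu(s).$$
The differential of this map has rank $\dim Z'$ on a dense $\Gamma$-stable open set. That set contains a point $(1,s)$ with $s\in\Sigma$. By Step 1, the orbit $\Gamma\mu(s)$ has dimension $\dim Z'$, so it is open in $Z'$. Hence all truncations over some nonempty open subset $\Sigma'\subset\Sigma\cap Z^\circ$ are isomorphic.

**Step 3: the VOAs over $\Sigma'$ are isomorphic.**

Form words as in Section 3, using the frame vectors of weights $1,\dots,w$ as generators. Let $G_n(s)$ be the matrix of the numbers $W'W\mathbf 1$, where $W$ goes from $0$ to $n$ and $W'$ goes from $n$ to $0$.

The rewriting in the proof of Lemma 3.1 computes these numbers from the truncation alone. So the rank of $G_n$ is constant on $\Sigma'$.

The entries of $G_n$ are regular, and its rank is at most $d_n$. The rank equals $d_n$ at $s_0$, because $V^{s_0}$ is simple and generated by these vectors. It therefore equals $d_n$ on a nonempty open set. That set meets $\Sigma'$ by irreducibility, so the rank is $d_n$ throughout $\Sigma'$.

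Thus for $s\in\Sigma'$ the vectors $W\mathbf 1$ span $V^s$, and the linear relations among them are determined by the truncation. An isomorphism of truncations therefore extends to a linear isomorphism that intertwines the generating fields. This is an isomorphism of VOAs, and Theorem A follows. ∎

**Proof of the Corollary.** (1) There are finitely many modular categories with at most $N$ simple objects [BNRW]. Fix one of them. The relation $(ST)^3=S^2$ in the modular representation determines $c$ modulo $4$. Lemmas 6.2 and 6.3, applied to the span of the characters, give $-r-c/24\le r/12$. So only finitely many values $c\le N$ occur, and Theorem A applies to each.

(2) For $\sigma\in\operatorname{Aut}(\mathbb C)$, the conjugate $V^\sigma$ is strongly rational. It has the same rational central charge and the same number of simple modules as $V$. By (1), $V$ has finitely many conjugates up to isomorphism.

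Choose $w\ge2$ such that $V$ is strongly generated in weights at most $w$. The $\Gamma$-orbit of the truncation of $V$ has finitely many conjugates. It is therefore defined over $\overline{\mathbb Q}$, and contains a point over a number field $K$. In the corresponding basis, all the matrices $G_n$ have entries in $K$. The $K$-span of the vectors $W\mathbf 1$ is then a $K$-form of $V$. ∎
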